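# Extending Lusztig's map from the Weyl group to the loop Lie algebra

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Fix a complex connected reductive group $G$ with Lie algebra $\mathfrak g$, Cartan subalgebra $\mathfrak t$ and Weyl group $W$. We write $\underline W$ for the set of conjugacy classes of $W$, and $m_C=\dim\mathfrak t^w$ for $w\in C\in\underline W$. Unipotent classes are identified with nilpotent orbits and ordered by closure. For an orbit $\mathcal O$ let $d_{\mathcal O}=(\dim\mathfrak g-\dim\mathfrak t-\dim\mathcal O)/2$.

Lusztig [L1] constructed a map $\Phi$ from $\underline W$ onto the set of unipotent classes. He proved in [L2], and in every characteristic in [L3], that $m_C$ is smallest on $\Phi^{-1}(\mathcal O)$ at a single class $\Psi(\mathcal O)$. We extend $\Phi$ and $\Psi$ to a much larger domain.

Let $\chi:\mathfrak g\to\mathfrak c=\mathfrak t/W$ be the adjoint quotient and $\Delta$ the discriminant. Let $X$ be the set of $x\in\mathfrak c(\mathbf C[[t]])$ with $x(0)=\chi(0)$ and $\Delta(x)\ne0$. It parametrizes the conjugacy classes of topologically nilpotent regular semisimple elements of $\mathfrak g((t))$. The centralizer of such an element is a maximal torus, and so determines a class $C\in\underline W$, the *type* of $x$ [KL]. Put $\ell(x)=\operatorname{val}\Delta(x)$. A point is *shallow* if it minimizes $\ell$ among the points of its type. Let
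$$Z_{\mathcal O}=X\cap\chi(\overline{\mathcal O}+t\mathfrak g[[t]]).$$

**Theorem 0.2.** *(a) For every $x\in X$ the set $\{\mathcal O;\ x\in Z_{\mathcal O}\}$ has a least element $\tilde\Phi(x)$.*

*(b) If $x$ is shallow of type $C$, then $\tilde\Phi(x)=\Phi(C)$.*

*(c) Each fibre $\tilde\Phi^{-1}(\mathcal O)$ is irreducible and locally closed, of codimension $d_{\mathcal O}$. The minimum of $\ell$ on it is attained exactly at the shallow points of type $\Psi(\mathcal O)$.*

**0.3.** Parts (a) and (b) are Conjectures 1.15 and 1.16 of Yun [Y]. That paper identifies $\Psi$ with the Kazhdan–Lusztig map and shows that $\Phi(C)$ is the least orbit for a generic point of type $C$. It proves (a) in types $A,C,G_2$ and for certain types of $x$ in other groups. Wang, Wen and Wen [WWW] proved (a) in types $B,D$; homogeneous elements of classical groups had been treated in [JY]. A related uniqueness statement, for the braids attached to isoclinic irregular classes, is in [KW]. The stratification in (c) was anticipated in [Y, 11.6].

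By [Y, 3.5], statement (a) reduces to simple groups. What remains, and what we prove in Sections 1–3, is (a) for $F_4,E_6,E_7,E_8$. The proof combines Yun's codimension formula with the cyclic elements of [EKV]. It uses the standard tables of nilpotent orbits, but no computer. Parts (b), (c) are deduced in 4.1. In 4.2 we show that the analogue of (a) can fail for the map $\Phi$ in bad characteristic.

Our second result sharpens Lusztig's theorem on $\underline W$ itself. Write $C\to C'$ if $m_{C'}=m_C+1$ and $ws\in C'$ for some $w\in C$ and some reflection $s$.

**Theorem 0.4.** *Let $\mathcal O$ be a unipotent class of a connected reductive group in any characteristic. Every $C\in\Phi^{-1}(\mathcal O)$ is the end of a chain $\Psi(\mathcal O)\to\dots\to C$ lying in $\Phi^{-1}(\mathcal O)$.*

This contains the uniqueness of the minimum of $m_C$. It is derived in 4.3 and 4.4 from the description of $\Phi$ in [L3]. A different description of the fibres, for the finer map from $\underline W$ to strata, appears in [L4, 1.4].

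## 1. Leading terms

**1.1.** Let $w\in C$ have order $N$, and put
$$\mathfrak t_w^+=\Big\{\sum_{j>0}y_jt^{j/N};\ y_j\in\mathfrak t,\ wy_j=e^{2\pi ij/N}y_j\Big\}.$$
The points of type $C$ are the points of $X$ in $\chi(\mathfrak t_w^+)$. Let $Z^C$ be their closure in $X$. We use the following results of [Y, 1.11, 1.14 and §§4–6].

(a) *$Z_{\mathcal O}$ is closed and irreducible of codimension $d_{\mathcal O}$. It equals $Z^{\Psi(\mathcal O)}$, and the shallow points of type $\Psi(\mathcal O)$ are dense in it.*

(b) *If $x$ is shallow of type $C$, then $\Phi(C)$ is a minimal element of $\{\mathcal O;\ x\in Z_{\mathcal O}\}$. For generic such $x$ it is the only one.*

In particular, distinct orbits give distinct sets $Z_{\mathcal O}$.

On each open set $\{\ell\le j\}$ these subsets are defined by finitely many coefficients, and codimension is computed in a jet space. When taking images under $\chi$ we discard the points with $\Delta=0$. This does not affect irreducibility or codimension.

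**1.2.** A *fork* is a pair of distinct orbits $\mathcal O_1,\mathcal O_2$ covered by a common orbit in the closure order. It is *resolved* if
$$Z_{\mathcal O_1}\cap Z_{\mathcal O_2}\subset\bigcup_{\mathcal O\le\mathcal O_1,\ \mathcal O\le\mathcal O_2}Z_{\mathcal O}.$$

(a) *If every fork is resolved, then 0.2(a) holds.*

This is Newman's diamond argument. The set $P=\{\mathcal O;\ x\in Z_{\mathcal O}\}$ is upward closed, and it contains the regular orbit by the Kostant section. We show by induction that each $\mathcal O\in P$ lies above only one minimal element of $P$.

Let $M_1,M_2<\mathcal O$ be minimal in $P$. Choose $\mathcal O_i\ge M_i$ covered by $\mathcal O$. Either $\mathcal O_1=\mathcal O_2$, or these orbits form a fork. In both cases some minimal element of $P$ lies below both. By induction it equals both $M_1$ and $M_2$.

**1.3.** Until the end of Section 3, $G$ is simple. Let $a_d$ run through homogeneous generators of $\mathbf C[\mathfrak c]$, with $d$ the degree. For rational $\nu>0$ define $X_{\ge\nu}$ by the conditions $\operatorname{val}a_d\ge\nu d$ for all $d$. Define $X_{>\nu}$ by the strict inequalities. The codimension of $X_{\ge\nu}$ is $\sum_d(\lceil\nu d\rceil-1)$.

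For $x\in X_{\ge\nu}$, let $\lambda_\nu(x)\in\mathfrak c$ be the point whose $a_d$-coordinate is the coefficient of $t^{\nu d}$ in $a_d(x)$. Thus $\lambda_\nu$ is a coordinate projection onto a subspace $\mathfrak c_\nu$, and $X_{>\nu}=\lambda_\nu^{-1}(0)$.

When an integer $n$ is fixed we write $\lambda=\lambda_{1/n}$. If $Z_{\mathcal O}\subset X_{\ge1/n}$, let $Y(\mathcal O)$ be the closure of $\lambda(Z_{\mathcal O})$. This is a cone for the action of homotheties on $\mathfrak c$. A one-dimensional irreducible cone will be called a line. From 1.1(a) we get:

(a) *Let $w\in\Psi(\mathcal O)$. Then $Z_{\mathcal O}\subset X_{\ge1/n}$ if and only if all eigenvalues of $w$ have order at most $n$. In that case $Y(\mathcal O)=\chi(V)$, where $V$ is the $e^{2\pi i/n}$-eigenspace of $w$.*

(b) *If $d_{\mathcal O}=\operatorname{codim}X_{\ge1/n}+\dim\mathfrak c_{1/n}-\dim Y(\mathcal O)$, then $Z_{\mathcal O}=\lambda^{-1}(Y(\mathcal O))$.*

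Indeed, in (b) the right-hand side is irreducible, contains $Z_{\mathcal O}$, and has the same codimension.

Call $y\in V$ *special* if some root vanishes on $y$ but not on $V$.

(c) *Let $V'$ be the $e^{2\pi i/n}$-eigenspace of $w'\in W$. If $y\in V$ is not special and $\chi(y)\in\chi(V')$, then $\chi(V)\subset\chi(V')$.*

After conjugating $w'$ we have $y\in V'$. Then $w^{-1}w'$ fixes $y$, so it is a product of reflections in roots vanishing on $y$. Hence it fixes $V$ pointwise, and $V\subset V'$.

**1.4.** Let $e\in\mathcal O$ be nonzero. Let $h$ be the neutral element of an $\mathfrak{sl}_2$-triple through $e$, and $\mathfrak g=\bigoplus\mathfrak g_j$ the corresponding grading. The *height* of $\mathcal O$ is the largest $k$ with $\mathfrak g_k\ne0$. Put $U=\mathfrak g_{-k}$ and $R=Z_G(e,h)$. For $\xi=e+t\xi_1+t^2\xi_2+\cdots$, let $F(\xi)$ be the component of $\xi_1$ in $U$.

For $\nu=2/(k+2)$, the element $t^{-\nu}\operatorname{Ad}(t^{\nu h/2})\xi$ tends to $e+F(\xi)$ as $t\to0$. Therefore

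(a) *$Z_{\mathcal O}\subset X_{\ge\nu}$ and $\lambda_\nu\chi(\xi)=\chi(e+F(\xi))$.*

If $F(\xi)=0$, the same computation applies with $\nu=2/(k+1)$ and with the component of $\xi_1$ in $\mathfrak g_{1-k}$.

Suppose $k=2n-2$. Then $a_d(e+F)$ is homogeneous of degree $d/n$ in $F\in U$, and $Y(\mathcal O)$ is the closure of $\chi(e+U)$. By [EKV, Theorem 1.1], some $e+F$ is not nilpotent when $k$ is even. So $Y(\mathcal O)\ne0$, and $Y(\mathcal O)$ is a line if $\dim U=1$.

**1.5.** Let $\mathcal O_1$ have height $2n-2$, with $e,U,R$ as in 1.4. Put $\Omega=\overline{\mathcal O}_1+t\mathfrak g[[t]]$. Let $f$ be a homogeneous function of positive degree on $\mathfrak c$ that does not vanish identically on $Y(\mathcal O_1)$. Let $\tilde f=f\lambda\chi$, a function on $\Omega$. For $H\subset U$ put
$$D_H=\{\xi\in e+t\mathfrak g[[t]];\ F(\xi)\in H\}.$$

(a) *Each irreducible component $D$ of $\{\tilde f=0\}$ is the closure of $G\cdot D_H$, for some irreducible component $H$ of $\{F\in U;\ f\chi(e+F)=0\}$. If $\dim U=1$, then $\{\tilde f=0\}=\{\lambda\chi=0\}$ and this set is irreducible.*

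The component $D$ has codimension $1$ in $\Omega$, while the boundary of $\mathcal O_1$ has codimension at least $2$. So a dense part of $D$ lies over $\mathcal O_1$. By 1.4(a), the zero set of $\tilde f$ over $\mathcal O_1$ is the union of the irreducible sets $G\cdot D_H$. This proves the first assertion. If $\dim U=1$, then $f$ vanishes on the line $Y(\mathcal O_1)$ only at $0$, and $H=\{0\}$.

Now let $\mathcal O_2,\mathcal O_3$ be orbits such that
$$Z_{\mathcal O_2}\subset X_{\ge1/n},\qquad\mathcal O_3\le\mathcal O_1,\qquad\mathcal O_3\le\mathcal O_2,\qquad d_{\mathcal O_3}=d_{\mathcal O_1}+1.$$
Put $B_0=\{F\in U;\ \chi(e+F)\in Y(\mathcal O_2)\}$. The next two statements are our main tool.

(b) *Suppose $B_0$ lies in a hypersurface $B\subset U$ whose irreducible components are permuted transitively by $R$. Then $Z_{\mathcal O_1}\cap Z_{\mathcal O_2}\subset\bigcup_{\mathcal O<\mathcal O_1}Z_{\mathcal O}$.*

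(c) *Suppose $\dim U=1$ and $Y(\mathcal O_1)\not\subset Y(\mathcal O_2)$. Then $Z_{\mathcal O_1}\cap Z_{\mathcal O_2}=Z_{\mathcal O_1}\cap X_{>1/n}=Z_{\mathcal O_3}$.*

In both cases we can choose $f$ as above vanishing on $Y(\mathcal O_2)$. Then $\tilde f$ vanishes on $\overline{\mathcal O}_3+t\mathfrak g[[t]]$. Let $D$ be a component of $\{\tilde f=0\}$ containing this set.

The closure of $\chi(D)$ is a proper irreducible subset of $Z_{\mathcal O_1}$. It contains $Z_{\mathcal O_3}$, which has codimension $1$ in $Z_{\mathcal O_1}$ by 1.1(a). Hence
$$\chi(D)\subset Z_{\mathcal O_3}.$$

Let $H$ be attached to $D$ by (a). Then $\chi(e+H)\subset Y(\mathcal O_3)\subset Y(\mathcal O_2)$, so $H\subset B_0$.

In case (b), $H$ is therefore a component of $B$. Since $D$ is $R$-stable, it contains $D_B$. Suppose $x\in Z_{\mathcal O_1}\cap Z_{\mathcal O_2}$ lay in no $Z_{\mathcal O}$ with $\mathcal O<\mathcal O_1$. Then $x=\chi(\xi)$ with $\xi\in e+t\mathfrak g[[t]]$ and $F(\xi)\in B_0$. Thus $x\in\chi(D)\subset Z_{\mathcal O_3}$, a contradiction.

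In case (c) we have $Y(\mathcal O_1)\cap Y(\mathcal O_2)=0$, and (a) gives
$$Z_{\mathcal O_3}\subset Z_{\mathcal O_1}\cap Z_{\mathcal O_2}\subset Z_{\mathcal O_1}\cap X_{>1/n}=\chi(D)\subset Z_{\mathcal O_3}.$$

## 2. Types $F_4,E_6,E_7,E_8$

**2.1.** Orbits carry their Bala–Carter names, and classes in $W$ carry the names of [Ca1]. Dimensions, weighted Dynkin diagrams and the groups $R^0$ are in [Ca2, 13.1]. The closure order is in [Sp], and in Bala–Carter notation in [FJLS]. The values of $\Psi$ are in [L3, §2].

The height is the value of the highest root $\theta$ on $h$. One has $\dim U=1$ exactly when the simple root not orthogonal to $\theta$ has a nonzero label.

In 2.2–2.5 we list all forks, as read off from the closure diagrams. Most appear in the tables. In each row:

- $\mathcal O_1$ has even height $k_1=2n-2$ and $\dim U=1$;
- $\mathcal O_2$ has height $k_2\le k_1$;
- $\mathcal O_3$ lies below both, and $d_{\mathcal O_3}=d_{\mathcal O_1}+1$.

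(a) *In each row, $Z_{\mathcal O_1}\cap Z_{\mathcal O_2}=Z_{\mathcal O_3}$.*

By 1.5(c) it suffices to see that $Y(\mathcal O_1)\not\subset Y(\mathcal O_2)$. If $k_2<k_1$, then $Y(\mathcal O_2)=0$ by 1.4(a).

If $k_2=k_1$, then $\dim U=1$ for $\mathcal O_2$ as well, so both cones are lines. The pair $(\operatorname{codim}X_{\ge1/n},\dim\mathfrak c_{1/n})$ has the following values:

- for $n=6$, it is $(2,2),(3,2),(7,3),(16,4)$ in types $F_4,E_6,E_7,E_8$;
- for $n=12$ in type $E_8$, it is $(6,2)$.

So 1.3(b) applies to both orbits, except in the row $(A_5,D_5(a_1)+A_1)$ of $E_8$. The two lines are then distinct, because $Z_{\mathcal O_1}\ne Z_{\mathcal O_2}$. In the excepted row the orbits lie below $A_5+A_1$ and $D_5(a_1)+A_2$ respectively. Their lines are the lines of those two orbits, and so are distinct too.

**2.2. Type $F_4$.**

| $\mathcal O_1$ | $\mathcal O_2$ | $\mathcal O_3$ | $k_1,k_2$ | $d_{\mathcal O_1}$ |
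|---|---|---|---|---|
| $B_3$ | $C_3$ | $F_4(a_3)$ | 10, 10 | 3 |
| $B_2$ | $\tilde A_2+A_1$ | $A_2+\tilde A_1$ | 6, 5 | 6 |

The other fork is $(\tilde A_2,A_2+\tilde A_1)$; see 3.1.

**2.3. Type $E_6$.**

| $\mathcal O_1$ | $\mathcal O_2$ | $\mathcal O_3$ | $k_1,k_2$ | $d_{\mathcal O_1}$ |
|---|---|---|---|---|
| $A_5$ | $D_5(a_1)$ | $A_4+A_1$ | 10, 10 | 4 |
| $D_4$ | $A_4+A_1$ | $D_4(a_1)$ | 10, 8 | 6 |
| $A_3$ | $2A_2+A_1$ | $A_2+2A_1$ | 6, 5 | 10 |

The other fork is $(2A_2,A_2+2A_1)$; see 3.2.

**2.4. Type $E_7$.**

| $\mathcal O_1$ | $\mathcal O_2$ | $\mathcal O_3$ | $k_1,k_2$ | $d_{\mathcal O_1}$ |
|---|---|---|---|---|
| $E_6$ | $E_7(a_3)$ | $E_6(a_1)$ | 22, 18 | 3 |
| $D_6$ | $E_6(a_1)$ | $E_7(a_4)$ | 18, 16 | 4 |
| $D_6(a_1)$ | $A_6$ | $E_7(a_5)$ | 14, 12 | 6 |
| $D_5+A_1$ | $A_6$ | $E_7(a_5)$ | 14, 12 | 6 |
| $D_5$ | $E_7(a_5)$ | $E_6(a_3)$ | 14, 10 | 7 |
| $A_5'$ | $A_5+A_1$ | $A_4+A_2$ | 10, 10 | 9 |
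| $A_5'$ | $D_5(a_1)+A_1$ | $A_4+A_2$ | 10, 10 | 9 |
| $A_5+A_1$ | $D_5(a_1)+A_1$ | $A_4+A_2$ | 10, 10 | 9 |
| $D_5(a_1)$ | $A_4+A_2$ | $A_4+A_1$ | 10, 8 | 10 |
| $A_5''$ | $A_4+A_2$ | $A_4$ | 10, 8 | 12 |
| $D_4+A_1$ | $A_4+A_1$ | $A_3+A_2+A_1$ | 10, 8 | 12 |
| $A_4$ | $A_3+A_2+A_1$ | $A_3+A_2$ | 8, 6 | 13 |
| $D_4$ | $A_3+A_2+A_1$ | $D_4(a_1)$ | 10, 6 | 15 |
| $A_3$ | $2A_2+A_1$ | $A_2+2A_1$ | 6, 5 | 21 |
| $A_3$ | $2A_2$ | $A_2+2A_1$ | 6, 4 | 21 |
| $A_2$ | $4A_1$ | $(3A_1)'$ | 4, 3 | 30 |

There are six other forks:

- $(2A_2,A_2+3A_1)$, see 3.2;
- $((3A_1)'',(3A_1)')$, see 3.3;
- $(D_4(a_1),A_3+2A_1)$, see 3.4;
- $(E_6(a_3),D_6(a_2))$, see 3.5;
- $(D_5+A_1,D_6(a_1))$ and $((A_3+A_1)'',(A_3+A_1)')$, see 3.8.

**2.5. Type $E_8$.**

| $\mathcal O_1$ | $\mathcal O_2$ | $\mathcal O_3$ | $k_1,k_2$ | $d_{\mathcal O_1}$ |
|---|---|---|---|---|
| $E_7$ | $E_8(a_4)$ | $E_8(b_4)$ | 34, 28 | 4 |
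| $E_7(a_1)$ | $E_8(a_5)$ | $E_8(b_5)$ | 26, 22 | 6 |
| $E_8(b_5)$ | $D_7$ | $E_8(a_6)$ | 22, 22 | 7 |
| $E_7(a_2)$ | $E_8(a_6)$ | $D_7(a_1)$ | 22, 18 | 8 |
| $E_6+A_1$ | $D_7(a_1)$ | $E_8(b_6)$ | 22, 18 | 9 |
| $E_7(a_3)$ | $E_8(b_6)$ | $E_6(a_1)+A_1$ | 18, 16 | 10 |
| $E_6(a_1)+A_1$ | $A_7$ | $D_7(a_2)$ | 16, 15 | 11 |
| $E_6$ | $E_8(b_6)$ | $E_6(a_1)$ | 22, 16 | 12 |
| $D_6$ | $E_6(a_1)+A_1$ | $D_5+A_2$ | 18, 16 | 12 |
| $E_6(a_1)$ | $D_7(a_2)$ | $E_7(a_4)$ | 16, 14 | 13 |
| $E_7(a_4)$ | $A_6+A_1$ | $A_6$ | 14, 12 | 14 |
| $D_6(a_1)$ | $A_6$ | $E_8(a_7)$ | 14, 12 | 15 |
| $D_5+A_1$ | $E_8(a_7)$ | $E_7(a_5)$ | 14, 10 | 16 |
| $A_5+A_1$ | $D_5(a_1)+A_2$ | $A_4+A_3$ | 10, 10 | 19 |
| $D_5$ | $E_7(a_5)$ | $E_6(a_3)$ | 14, 10 | 20 |
| $D_4+A_2$ | $A_4+A_3$ | $A_4+A_2+A_1$ | 10, 9 | 21 |
| $A_5$ | $A_4+A_3$ | $A_4+A_2$ | 10, 9 | 22 |
| $A_5$ | $D_5(a_1)+A_1$ | $A_4+A_2$ | 10, 10 | 22 |
| $D_5(a_1)+A_1$ | $A_4+A_2+A_1$ | $A_4+A_2$ | 10, 8 | 22 |
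| $D_5(a_1)$ | $A_4+A_2$ | $A_4+A_1$ | 10, 8 | 25 |
| $D_4+A_1$ | $A_4+A_1$ | $A_3+A_2+A_1$ | 10, 8 | 28 |
| $A_4$ | $D_4(a_1)+A_2$ | $A_3+A_2$ | 8, 6 | 30 |
| $D_4$ | $A_3+A_2+A_1$ | $D_4(a_1)$ | 10, 6 | 36 |
| $A_3+A_1$ | $2A_2+2A_1$ | $2A_2+A_1$ | 6, 5 | 38 |
| $A_3$ | $2A_2+A_1$ | $A_2+2A_1$ | 6, 5 | 46 |
| $A_2$ | $4A_1$ | $3A_1$ | 4, 3 | 63 |

There are five other forks:

- $(D_4(a_1),A_3+2A_1)$, see 3.4;
- $(E_6(a_3)+A_1,D_6(a_2))$, see 3.5;
- $(E_6(a_3),A_5+A_1)$ and $(E_6(a_3),D_5(a_1)+A_2)$, see 3.6;
- $(A_4+A_1,2A_3)$, see 3.7.

## 3. The remaining forks

In each fork, $\mathcal O_1$ is the orbit written first. In 3.1–3.4 it covers exactly one orbit $\mathcal O_3$, and this orbit satisfies $\mathcal O_3\le\mathcal O_2$ and $d_{\mathcal O_3}=d_{\mathcal O_1}+1$. In those four subsections it is therefore enough to find a hypersurface $B$ as in 1.5(b).

**3.1.** Take $(\tilde A_2,A_2+\tilde A_1)$ in $F_4$. Here $n=3$ and $\mathcal O_3=A_1+\tilde A_1$.

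The map $\Psi$ sends both orbits to the classes with the same names. By 1.3(a), $Y(\mathcal O_1)$ and $Y(\mathcal O_2)$ are the lines given by Coxeter eigenvectors of a short and of a long $A_2$. The roots vanishing on the first vector are long, and those vanishing on the second are short. So the lines differ, and $B_0=\{F;\ \chi(e+F)=0\}$.

The group $R^0$ has type $G_2$ and $U$ is its $7$-dimensional module. Thus $\chi(e+F)$ depends only on the value $q(F)$ of the invariant quadratic form, and it is nonzero when $q(F)\ne0$. We take $B=\{q=0\}$.

**3.2.** Take $(2A_2,A_2+2A_1)$ in $E_6$ (resp. $(2A_2,A_2+3A_1)$ in $E_7$). Here $n=3$, and $\mathcal O_3=A_2+A_1$ (resp. $A_2+2A_1$). Let $M$ be the irreducible $\mathfrak g$-module of dimension $27$ (resp. $56$).

By 1.3(a), $Y(\mathcal O_2)$ is the line given by a Coxeter eigenvector of $A_2$. This vector has eigenvalue $0$ on $M$ with multiplicity $9$ (resp. $20$).

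Choose $e$ regular in a Levi subalgebra $\mathfrak l$ of type $2A_2$. Then $\mathfrak l\cap U=\mathbf CF_1\oplus\mathbf CF_2$, where $F_i$ is the lowest root vector of the $i$-th factor. As a module for $2A_2$, $M$ consists of:

- one (resp. two) tensor products of $3$-dimensional modules of the two factors;
- some $3$-dimensional modules of a single factor;
- no (resp. two) trivial modules.

On a $3$-dimensional module of the $i$-th factor, the eigenvalues of $e+c_1F_1+c_2F_2$ are the cube roots of $\pm c_i$. If $c_1c_2\ne0$, the eigenvalue $0$ on $M$ therefore has multiplicity at most $3$ (resp. $8$). Hence $B_0\cap\mathfrak l\subset\mathbf CF_1\cup\mathbf CF_2$.

The group $R^0$ has type $G_2$ (resp. $G_2\times A_1$). The module $U$ is the sum of the $7$-dimensional module and a module of dimension $1$ (resp. $3$). This follows by restricting $\mathfrak g$ to $A_2\times G_2$, in which $e$ is regular in $A_2$ (resp. to $C_3\times G_2$, in which $e$ has Jordan type $(3,3)$ in $C_3$).

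So the quotient $\pi:U\to U/\!/R^0=\mathbf C^2$ is given by a quadratic form on the first summand and a linear (resp. quadratic) form on the second. The subspace $\mathfrak l\cap U$ is the zero weight space of $U$, and it maps onto $\mathbf C^2$. Since $\chi(e+F)$ depends only on $\pi(F)$, we get
$$B_0\subset B:=\pi^{-1}\pi(\mathbf CF_1)\cup\pi^{-1}\pi(\mathbf CF_2).$$
Each of these two sets is a hyperplane or a quadric of rank at least $3$, so it is irreducible. They are interchanged by an element of $R$ that interchanges the two factors of $\mathfrak l$. Such an element exists in a Levi subgroup of type $A_5$.

**3.3.** Take $((3A_1)'',(3A_1)')$ in $E_7$. Here $n=2$ and $\mathcal O_3=2A_1$.

The class $\Psi(\mathcal O_2)$ contains the longest element of a parabolic subgroup of type $D_4$. By 1.3(a), $Z_{\mathcal O_2}\subset X_{\ge1/2}$, and $Y(\mathcal O_2)$ is the image of the Cartan subalgebra of $D_4$. Its points have eigenvalue $0$ with multiplicity at least $8$ on the $56$-dimensional module $M$.

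The group $R^0$ has type $F_4$, and $U$ is the exceptional Jordan algebra. The diagonal elements $F=c_1F_1+c_2F_2+c_3F_3$ come from the three factors of the Levi subalgebra $(3A_1)''$, and they map onto $U/\!/R^0$.

The eigenvalues of $e+F$ on $M$ are $\pm\sqrt{c_1}\pm\sqrt{c_2}\pm\sqrt{c_3}$, together with $\pm\sqrt{c_i}$ taken $8$ times each. If $c_1c_2c_3\ne0$, at most two of them vanish. So $B_0$ lies in the irreducible cubic $B=\{\det=0\}$.

**3.4.** Take $(D_4(a_1),A_3+2A_1)$ in $E_7$ or $E_8$. Here $n=4$, and $\mathcal O_3$ is $(A_3+A_1)'$ or $A_3+A_1$.

The element $e$ has Jordan type $(5,3)$ in a Levi subalgebra $\mathfrak l$ of type $D_4$, and the $2$-dimensional space $U$ lies in $\mathfrak l$. The eigenspace in 1.3(a) is $V=\{(a,ia,b,ib)\}$.

A root of $G$ restricts on $D_4$ to zero, to a root, or to a weight of one of the three $8$-dimensional modules. Hence the special vectors of $V$ are given by $ab(a^4-b^4)=0$. At each of them, one of the Pfaffians $P_1,P_2,P_3$ of these three modules vanishes.

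By 1.3(a), $Y(\mathcal O_2)$ is a line, while $\chi(V)$ has dimension $2$. So 1.3(c) shows that $B_0$ lies in
$$B=\{F\in U;\ (P_1P_2P_3)(e+F)=0\}.$$
Each $P_j(e+F)$ is a linear form on $U$. It is nonzero, because $P_j$ does not vanish on $V$.

The normalizer of $\mathfrak l$ in $G$ induces triality on $D_4$, and triality preserves the orbit $(5,3)$. Hence $R$ permutes the three linear forms transitively, up to sign.

**3.5.** Let $G$ have type $E_7$ or $E_8$, and let $n=6$. The class $\Psi(E_6(a_3))$ is $E_6(a_2)$. Let $w\in W(E_6)$ lie in this class. It is a regular element of $W(E_6)$, and its eigenspace $V$ has dimension $2$.

The centralizer $\Gamma$ of $w$ in $W(E_6)$ acts on $V$ as the reflection group $G_5$, of degrees $6,12$ (see [Spr]). It acts on the set of lines of $V$ through the tetrahedral group. The orbits have sizes $4,4,6$ or $12$, and the eight reflecting lines form the two orbits of size $4$.

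(a) *The special lines of $V$ are exactly the eight reflecting lines.*

A root of $G$ restricts on $E_6$ to zero, to a root, or to plus or minus a weight of the $27$-dimensional module. If a linear form is nonzero on $V$, its six translates under $w$ are distinct and have the same kernel in $V$.

So the $72$ roots of $E_6$ give at most $12$ lines. These include the reflecting lines and form a $\Gamma$-stable set, so there are no others. The $27$ weights give a $\Gamma$-stable set of at most $4$ lines, which must be reflecting. This proves (a).

Let $Y'=Y(A_5)$, with $A_5$ replaced by $A_5'$ in type $E_7$, and let $Y''=Y(D_5(a_1)+A_1)$. By 2.1 these are distinct lines. They lie in $\chi(V)$, since both orbits lie below $E_6(a_3)$. From (a) and 1.3(c) we obtain:

(b) *The inverse images of $Y'$ and $Y''$ in $V$ are the two $\Gamma$-orbits of special lines.*

Now let $\mathcal O_2=D_6(a_2)$. Let $\mathcal O_1$ be $E_6(a_3)$ in type $E_7$ and $E_6(a_3)+A_1$ in type $E_8$. In the second case $\Psi(\mathcal O_1)=E_6(a_2)+A_2$, so $Y(\mathcal O_1)=\chi(V)$ in both cases. The class $\Psi(\mathcal O_2)$ is $D_6(a_2)+A_1$ or $2D_4$, so $\dim Y(\mathcal O_2)=2$.

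Both orbits have $d_{\mathcal O}=8$ in type $E_7$ and $d_{\mathcal O}=18$ in type $E_8$. Thus 1.3(b) applies to them, and $Y(\mathcal O_1)\ne Y(\mathcal O_2)$. By 1.3(c) and (b),
$$Z_{\mathcal O_1}\cap Z_{\mathcal O_2}\subset\lambda^{-1}(Y')\cup\lambda^{-1}(Y'').$$
By 2.1, the two sets on the right are $Z_{A_5'}$ and $Z_{D_5(a_1)+A_1}$ in type $E_7$. In type $E_8$ they are $Z_{A_5+A_1}$ and $Z_{D_5(a_1)+A_2}$. These orbits lie below both $\mathcal O_1$ and $\mathcal O_2$, so the fork is resolved.

**3.6.** In $E_8$ let $\mathcal O_1=E_6(a_3)$. Let $\mathcal O_2$ be $A_5+A_1$ or $D_5(a_1)+A_2$, and let $\mathcal O_3$ be $A_5$ or $D_5(a_1)+A_1$ accordingly. We keep the notation of 3.5.

Choose $e$ regular in the subalgebra $A_5+A_1$ of $E_6$. Let $\sigma\in R$ act on $E_6$ as the involution fixing this subalgebra. The $2$-dimensional space $U$ has one line in $\mathfrak{sl}_6$ and one in $\Lambda^3\mathbf C^6\otimes\mathbf C^2$. So $\sigma$ acts on $U$ as a reflection.

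The invariants of $E_6$ of degrees $6$ and $12$, evaluated at $e+F$, give a $\sigma$-invariant map $U\to V/\Gamma=\mathbf C^2$. It is dominant, and its components have degrees $1$ and $2$. It is therefore the quotient by $\sigma$.

By 3.5(b), $B_0$ is the inverse image of one irreducible curve in $V/\Gamma$. So $\sigma$ permutes the components of $B_0$ transitively, and 1.5(b) applies.

The orbit $\mathcal O_1$ covers only $A_5$ and $D_5(a_1)+A_1$. Hence any $x\in Z_{\mathcal O_1}\cap Z_{\mathcal O_2}$ lies in $Z_{A_5}\cup Z_{D_5(a_1)+A_1}$. If $x\notin Z_{\mathcal O_3}$, then $\lambda(x)\in Y'\cap Y''=0$. In that case $x\in Z_{A_4+A_2}$ by 1.5(c), and $A_4+A_2$ lies below both $\mathcal O_1$ and $\mathcal O_2$.

**3.7.** Take $(A_4+A_1,2A_3)$ in $E_8$. The class $\Psi(2A_3)=2D_4(a_1)$ has order $4$, so $Z_{\mathcal O_2}\subset X_{>2/9}$. We have $d_{\mathcal O_1}=26$. The orbit $\mathcal O_3=D_4(a_1)+A_2$ lies below both orbits and has $d_{\mathcal O_3}=28$. It suffices to prove:

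(a) *$Z_{\mathcal O_1}\cap X_{>2/9}=Z_{\mathcal O_3}$.*

The orbit $\mathcal O_1$ has height $8$, with $\dim\mathfrak g_{-8}=1$ and $\dim\mathfrak g_{-7}=2$. By 1.5(a), the set $D=\{\lambda_{1/5}\chi=0\}\subset\Omega$ is irreducible of codimension $1$.

By 1.4, $\chi(D)\subset X_{\ge2/9}$. Inside $X_{\ge2/9}$, the subset $X_{>2/9}$ is the zero set of the coefficient $f$ of $t^4$ in $a_{18}$.

The function $f\chi$ is not identically zero on $D$. To see this, note that in $E_6$ the orbit $A_4+A_1$ has height $8$ and $d_{\mathcal O}=5=\operatorname{codim}X_{\ge1/5}$. So $Z_{A_4+A_1}=X_{\ge1/5}$ for $E_6$. This set contains points of $X_{\ge2/9}-X_{>2/9}$, and a lift of such a point lies in $D$ and has $f\chi\ne0$.

On $D\cap(e+t\mathfrak g[[t]])$, the function $f\chi$ is thus a nonzero $R$-invariant form of positive degree in the component of $\xi_1$ in $\mathfrak g_{-7}$.

Let $L$ be the Levi subgroup of type $A_4+A_1$ in which $e$ is regular, and let $S$ be its connected centre. Then $S$ has no fixed vector in $\mathfrak g_{-7}$, since the grading of $\operatorname{Lie}L$ is even. The product of the longest elements of $W$ and $W_L$ lifts to an element of $R$ that inverts $S$.

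So $\mathfrak g_{-7}$ is the sum of two weight lines of $S$, with opposite nonzero weights, and $R$ interchanges them. The zero set of our form is the union of these two lines.

Let $D'$ be the zero set of $f\chi$ in $D$. Its components have codimension $2$ in $\Omega$, while the boundary of $\mathcal O_1$ has codimension $4$. Hence the part of $D'$ over $\mathcal O_1$ is dense in $D'$. That part is irreducible by the previous paragraph.

We obtain irreducible closed sets
$$Z_{\mathcal O_1}\supsetneq\chi(D)\supsetneq\chi(D')=Z_{\mathcal O_1}\cap X_{>2/9}\supset Z_{\mathcal O_3}.$$
Comparing codimensions gives (a).

**3.8.** In $E_7$ take $(D_5+A_1,D_6(a_1))$ with $n=8$ (resp. $((A_3+A_1)'',(A_3+A_1)')$ with $n=4$).

For $\mathcal O_1$ we have $\dim U=1$. Apply 1.5(c) with both auxiliary orbits equal to $E_7(a_5)$ (resp. $2A_2$). This shows that $Z_{\mathcal O_1}\cap X_{>1/n}$ is $Z_{E_7(a_5)}$ (resp. $Z_{2A_2}$). These orbits lie below both members of the fork. So does $\mathcal O_0=D_5$ (resp. $A_3$). It remains to prove:

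(a) *If $x\in Z_{\mathcal O_1}\cap Z_{\mathcal O_2}$ and $\lambda(x)\ne0$, then $x\in Z_{\mathcal O_0}$.*

Fix a root $\alpha$. The roots orthogonal to it are $\pm\epsilon_i\pm\epsilon_j$ with $1\le i<j\le6$. Define $w,w_2\in W(D_6)$ by their negative cycles, all other indices being fixed:

- for $n=8$, $w$ has $(1234),(5)$, and $w_2$ has $(1234),(56)$;
- for $n=4$, $w$ has $(12),(3)$, and $w_2$ has $(12),(3),(4),(5)$.

Put $w_1=ws_\alpha$. By the tables of [L3], the elements $w,w_1,w_2$ lie in $\Psi(\mathcal O_0),\Psi(\mathcal O_1),\Psi(\mathcal O_2)$.

For $n=4$ the primes are identified as follows. The element $w_2$ is elliptic in $D_5$ and corresponds to the Jordan type $(5,2,2,1)$, which is $(A_3+A_1)'$. The roots fixed by $w_1$ form a system of type $A_3$, which characterizes the Levi type $(A_3+A_1)''$.

Let $\zeta=e^{2\pi i/n}$. The three elements have the same $\zeta$-eigenspace $\mathbf Cy$. The stabilizer $W_y$ has type $D_2+A_1$ (resp. $D_4+A_1$), the last factor being generated by $s_\alpha$.

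The stabilizer $N$ of the line $\mathbf Cy$ preserves $\pm\alpha$. This is clear for $n=4$. For $n=8$, the group $N/W_y$ is cyclic, and its element $w$ preserves exactly one of the three factors $A_1$.

Let $K$ be the set of arcs $x$ with $\operatorname{val}a_d(x)\ge d/n$ for all $d$ and $\lambda(x)=\chi(y)$. Homotheties preserve the sets $\chi(\mathfrak t_v^+)$ and act transitively on $\chi(\mathbf Cy)-\{0\}$. So we may assume $x\in K$. For the same reason, for $v=w,w_1,w_2$, the closure of $\chi(\mathfrak t_v^+)$ meets $K$ in the closure of $K\cap\chi(\mathfrak t_v^+)$.

Put $s=t^{1/n}$. For $x\in K$, the rescaled point $s^{-1}\cdot x$ is an arc in $\mathfrak c$ centred at $\chi(y)$. The map $\mathfrak t/W_y\to\mathfrak c$ is étale at the image of $y$, so this arc lifts uniquely to an arc centred there. The lifts so obtained are exactly the arcs on which the substitution $s\mapsto\zeta s$ acts as $\zeta^{-1}w$.

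Now $\mathfrak t/W_y$ is the product of a quotient of $\alpha^\perp$ and of the line with coordinate $\alpha^2$. Both factors are preserved by $\zeta^{-1}w$. We thus obtain an isomorphism
$$K\cong P\times t\mathbf C[[t]],$$
where $P$ is the space of equivariant arcs in the first factor, with the prescribed centre.

Suppose $\xi\in\mathfrak t_v^+$ and $\chi(\xi)\in K$. Some $u\in N$ carries the leading coefficient of $\xi$ to $y$. The first coordinate of $\chi(\xi)$ is then determined by $u$ and the $\alpha^\perp$-component of $\xi$. The second coordinate is $\alpha(\xi)^2$.

There is a single space $A$ of series with values in $\alpha^\perp$ such that
$$\mathfrak t_{w_1}^+=A\oplus t^{1/2}\mathbf C[[t]]\alpha^\vee,\qquad\mathfrak t_w^+=A\oplus t\mathbf C[[t]]\alpha^\vee.$$
Hence the closures for $w_1$ and $w$ meet $K$ in $P'\times t\mathbf C[[t]]$ and $P'\times t^2\mathbf C[[t]]$, with the same closed set $P'\subset P$.

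Since $w_2$ fixes $\alpha$, the closure for $w_2$ meets $K$ inside $P\times t^2\mathbf C[[t]]$. Therefore $x\in P'\times t^2\mathbf C[[t]]$, which proves (a).

All forks are now resolved. By 1.2(a) and the results quoted in 0.3, this proves 0.2(a).

## 4. The fibres of $\tilde\Phi$ and $\Phi$

**4.1.** Statement 0.2(b) follows from 0.2(a) and 1.1(b). By 0.2(a) we also have
$$\tilde\Phi^{-1}(\mathcal O)=Z_{\mathcal O}-\bigcup_{\mathcal O'<\mathcal O}Z_{\mathcal O'}.$$
This set is open in $Z_{\mathcal O}$ and contains all shallow points of type $\Psi(\mathcal O)$. Together with 1.1(a), this gives the first assertion of 0.2(c).

The minimum of $\ell$ on $Z_{\mathcal O}$ is attained on an open irreducible subset $Z^0$. By density, $Z^0$ contains the shallow points of type $\Psi(\mathcal O)$. It remains to see that the type is constant on $Z^0$.

By Hensel's lemma, the type of a point of $Z^0$ depends only on a jet of bounded order. For a polynomial representative $x$, the type is the monodromy of the covering $\mathfrak t\to\mathfrak c$ along the image of a small circle around $t=0$. Since $\ell$ is constant on $Z^0$, one circle serves for all nearby $x$. So the type is locally constant in the classical topology, and hence constant. This proves 0.2(c).

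**4.2.** We have $Z^C\subset Z_{\Phi(C)}$ and $Z^{\Psi(\mathcal O)}=Z_{\mathcal O}$. So 0.2(a) says that the set $\{\Phi(C);\ x\in Z^C\}$ has a least element. This formulation makes sense for Lusztig's map in any characteristic $p$, with $X$ still taken over $\mathbf C$. It holds for good $p$, where $\Phi$ and the closure order do not depend on $p$.

(a) *It fails in type $G_2$ for $p=3$.*

Let $b$ and $b'$ be the products of the six short and of the six long roots. Each is a linear combination of the other and $a_2^3$.

For the class $A_1$, the leading coefficient of an element of $\mathfrak t_w^+$ is killed by a short root, so $\operatorname{val}b\ge4$ on $Z^{A_1}$. Both $Z^{A_1}$ and $\{\operatorname{val}b\ge4\}$ are irreducible of codimension $3$ (see [Y, 4.2]), so they are equal. In the same way $Z^{\tilde A_1}=\{\operatorname{val}b'\ge4\}$.

The point with $a_2=t^2$ and $b=t^4$ lies in both sets. It does not lie in $Z^{\{1\}}=X_{\ge1}$. For $p=3$ the map $\Phi$ is bijective, and $\Phi(A_1),\Phi(\tilde A_1)$ are distinct classes whose only common lower bound is $\{1\}$. This proves (a).

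**4.3.** We turn to Theorem 0.4. We may assume that the group is almost simple. In type $A$ there is nothing to prove, since $\Phi$ is bijective.

We describe classes of signed permutations by their cycle lengths, with a bar on each negative cycle. Multiplication by a suitable reflection performs each of the moves
$$[\bar a,\bar b]\to[a+b],\qquad[\overline{a+b}]\to[\bar a,b],\qquad[\bar a]\to[a],$$
the last one only in types $B,C$. Each move raises $m_C$ by $1$.

Consider type $C$, or types $B,D$ with $p=2$. By [L3, 1.4–1.6], every class in the fibre is obtained from $\Psi(\mathcal O)$ by moves $[\bar a,\bar a]\to[2a]$, and the intermediate classes lie in the fibre.

Now consider types $B,D$ with $p\ne2$. In [L3, 1.7] a class is encoded by a pair of partitions $(r_*,p_*)$, with $r_*$ in a certain set $\mathcal R$, and $\Phi$ takes their union. The partition $p_*$ lists the length of each positive cycle twice. An entry $r_j$ gives a negative cycle of length $r_j/2$ if it is even, and of length $(r_j+(-1)^j)/2$ if it is odd. Zero lengths are omitted.

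It is shown there that any class in the fibre arises from $\Psi(\mathcal O)$ by transferring pairs $(c,c)$ from $r_*$ to $p_*$. Here $c$ is even, or else the pair occupies places $2i,2i+1$ among the odd entries.

Each such transfer preserves the conditions defining $\mathcal R$, and the parities of the places of the other entries. It is the move $[\overline{c/2},\overline{c/2}]\to[c]$ or the move $[\overline{(c+1)/2},\overline{(c-1)/2}]\to[c]$. For $c=1$ the latter means $[\bar1]\to[1]$ and occurs only in type $B$. This proves 0.4 for classical groups.

**4.4.** For exceptional groups we use the tables of [L3, §2]. A fibre in bad characteristic is either a single class or a fibre in characteristic $0$. So we may take $p=0$.

We must show that each class of a fibre, other than the first one listed, is reached by an arrow from another class of that fibre. Deleting a vertex of a Carter diagram gives an arrow. This covers every case except the following, which are moves of 4.3.

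In $B_4\subset F_4$:

- $2A_1\to\tilde A_1$ is $[\bar1,\bar1,1,1]\to[\bar1,1,1,1]$;
- $4A_1\to2A_1+\tilde A_1$ is $[\bar1,\bar1,\bar1,\bar1]\to[\bar1,\bar1,\bar1,1]$;
- $A_3\to B_2$ is $[\bar2,\bar1,1]\to[\bar2,1,1]$;
- $A_3+\tilde A_1\to B_2+A_1$ is $[\bar2,\bar1,\bar1]\to[\bar2,2]$;
- $D_4\to B_3$ is $[\bar3,\bar1]\to[\bar3,1]$.

In $D_6\subset E_7$:

- $D_4(a_1)+2A_1\to A_3+A_2$ is $[\bar2,\bar2,\bar1,\bar1]\to[3,\bar2,\bar1]$.

In $D_8\subset E_8$:

- $2D_4(a_1)\to D_4(a_1)+A_3\to(2A_3)''$ is $[\bar2,\bar2,\bar2,\bar2]\to[4,\bar2,\bar2]\to[4,4]$;
- $2D_4\to D_6(a_2)+A_1$ is $[\bar3,\bar3,\bar1,\bar1]\to[\bar3,\bar3,2]$;
- $A_7+A_1\to D_5+A_2$ is $[\bar4,\bar2,\bar1,\bar1]\to[\bar4,3,\bar1]$;
- $D_8(a_3)\to A_7''$ is $[\bar4,\bar4]\to[8]$;
- $D_8(a_2)\to D_7(a_1)$ is $[\bar5,\bar3]\to[\bar5,\bar2,1]$;
- $D_8(a_1)\to D_7$ is $[\bar6,\bar2]\to[\bar6,\bar1,1]$.

It remains to check the target when two classes share a diagram. In $E_7$, the arrows ending at $(3A_1)''$, $(A_3+A_1)''$ and $A_5''$ already occur within one fibre of a Levi subgroup, of type $D_4$, $D_5$ and $E_6$ respectively. The map $\Phi$ is compatible with Levi subgroups [L1, 1.1], so these targets are correct.

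In the other ambiguous cases the required class is the one given by a parabolic subsystem. It is obtained as follows.

- From $5A_1$, take a subsystem $4A_1$ not contained in a $D_4$.
- From $A_3+3A_1=D_3+D_2+A_1$, delete a vertex of $D_2$.
- From $A_5+A_2$, delete a vertex of $A_2$.
- For $[4,4]$ and $[8]$, both classes of $W(D_8)$ with the given cycle type are reached, because the source class is stable under the diagram automorphism. One of the two is parabolic in $E_8$.

This completes the proof of Theorem 0.4.
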